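# Slow Fourier Decay, Absolute Continuity and the Dimension of Bernoulli Convolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how slowly the Fourier transform of an absolutely continuous self similar measure can decay. It is always $o((\log|\xi|)^{-1/2})$, and the exponent $1/2$ cannot be increased. In particular, absolute continuity does not imply power Fourier decay, even when the density is continuous. Combining the same estimate with a count of $\beta$-expansions, we show that the Bernoulli convolutions associated to quartic Salem numbers have dimension less than one.

## 1 Introduction

Given finitely many contracting similarities $S_i$ of $\mathbb R^d$ and a probability vector $(p_i)$, the associated self similar measure is the probability measure satisfying
$$\mu=\sum_i p_i\,\mu\circ S_i^{-1}.$$
We write $\hat\mu(\xi)=\int e^{-2\pi i\xi\cdot x}d\mu(x)$, and say that $\mu$ has power Fourier decay if $\hat\mu(\xi)=O(|\xi|^{-\delta})$ for some $\delta>0$.

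Our main question is what absolute continuity of $\mu$ implies about the decay of $\hat\mu$. Power decay is a standard ingredient in proofs of absolute continuity [13], and one would like to know whether it is necessary. Kittle and Kogler [9] recently showed that the density of $\mu$, if it exists, lies in $L^p$ for some $p>1$. Baker and Banaji [1] constructed self similar measures whose Fourier transforms tend to zero extremely slowly. To our knowledge, it has remained open whether an absolutely continuous self similar measure can fail to have power decay.

We answer this question and find the optimal exponent. Theorem 3.1 says that every absolutely continuous self similar measure satisfies
$$\hat\mu(\xi)=o\big((\log|\xi|)^{-1/2}\big).$$
Theorem 4.1 gives, for each $\alpha>1/2$, a self similar measure on the line with $L^2$ density and $|\hat\mu(3^n)|\geq cn^{-\alpha}$. For $\alpha>1$ the density is continuous. The following is a special case.

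**Example 1.** *Let $Z_0,Z_1,\dots$ be independent random variables whose law is the middle third Cantor measure, and let $t=\sum_{k\ge1}3^{-2^k}$. For large $A$, the law of $Z_1+\dots+Z_A+tZ_0$ is a self similar measure with a continuous density. It does not have power Fourier decay, so the density is not Hölder continuous.*

We then turn to Bernoulli convolutions $\nu_\beta$. It is a long standing question whether $\dim\nu_\beta<1$ for some $\beta\in(1,2)$ which is not a Pisot number, see [12, 16]. Theorem 5.1 shows that this happens when $\beta$ is a Salem number of degree four. Singularity for these parameters is announced in the preprint [11]. We know that work only through its abstract, which makes no claim about dimension, and we use nothing from it.

Parts of our argument resemble an idea of Kempton [8]. He iterates the self similarity equation for the density of $\nu_\beta$ along the tree of expansions of a point, stopping at an arbitrary cut set. This expresses the density as a weighted count of expansions, and gives a formula for the conditional measure on the set of expansions. We use cut sets in Section 3 to carry one large Fourier coefficient to every coarser scale. In Section 4 we estimate $\int|\hat\mu|^p$ by a weighted count of expansions of the frequency. In Section 5 we use similar conditional measures to turn large Fourier coefficients into a loss of dimension.

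The last section contains an application to exponential separation and some questions.

## 2 Preliminaries

We write $\|x\|$ for the distance from $x\in\mathbb R$ to the nearest integer. The letters $c,C$ denote positive constants which may change from line to line.

Write $S_i(x)=r_iO_ix+b_i$ with $O_i$ orthogonal. For a word $w$, let $S_w$, $O_w$, $r_w$ and $p_w$ be the corresponding compositions and products. A cut set is a finite set $\mathcal U$ of words such that each infinite sequence has exactly one prefix in $\mathcal U$. For any cut set,
$$\mu=\sum_{w\in\mathcal U}p_w\,\mu\circ S_w^{-1}.\tag{1}$$
The absolutely continuous and singular parts of $\mu$ each satisfy the self similarity equation, so $\mu$ is either absolutely continuous or singular. We use the following result.

**Theorem 2.1** (Kittle and Kogler [9, Theorem 1.1]). *If a self similar measure on $\mathbb R^d$ is absolutely continuous, then its density lies in $L^p$ for some $p>1$.*

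For $\beta\in(1,2)$, the Bernoulli convolution $\nu_\beta$ is the law of $\sum_{k\geq1}a_k\beta^{-k}$, where the $a_k$ are independent and uniform on $\{0,1\}$. Thus
$$|\hat\nu_\beta(\xi)|=\prod_{k<0}|\cos(\pi\xi\beta^{k})|.\tag{2}$$
It is exact dimensional [4]. Let $X_n=\sum_{k=1}^na_k\beta^{-k}$, and let $H_n$ be the Shannon entropy of $X_n$. The measure $\nu_\beta$ is self similar for the maps $x\mapsto\beta^{-n}x+y$ with weights $\mathbb P(X_n=y)$. The usual bound by the similarity dimension therefore gives
$$\dim\nu_\beta\leq\frac{H_n}{n\log\beta}\qquad\text{for every }n.\tag{3}$$

Erdős [3] proved that $\nu_\beta$ is singular when $\beta$ is a Pisot number, and Garsia [6] showed that in this case the right side of (3) is less than one for large $n$. In the other direction, $\nu_\beta$ is absolutely continuous for almost every $\beta$ [14], indeed outside a set of dimension zero [13], and it has dimension one for every transcendental $\beta$ [15]. Besides the quartic Salem numbers, [11] announces singularity for one non-Pisot number of degree 31.

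A Salem number of degree $D$ is an algebraic integer $\beta>1$ whose other conjugates are $1/\beta$ and $D-2\geq2$ numbers of modulus one. The quartic Salem numbers in $(1,2)$ are $1.7220\ldots$ and $1.8832\ldots$, which are roots of $x^4-x^3-x^2-x+1$ and $x^4-2x^3+x^2-2x+1$.

## 3 Fourier Decay from Absolute Continuity

In this section we prove the upper bound.

**Theorem 3.1.** *Let $\mu$ be an absolutely continuous self similar measure on $\mathbb R^d$. Then*
$$\int_2^\infty\sup_{|\xi|\geq R}|\hat\mu(\xi)|^2\,\frac{dR}{R}<\infty,$$
*and $\hat\mu(\xi)=o((\log|\xi|)^{-1/2})$ as $|\xi|\to\infty$.*

The proof needs two lemmas. Let $r=\min_ir_i$.

**Lemma 3.1.** *If $|\xi|\geq R>0$, then there is $\zeta$ with $R\leq|\zeta|<R/r$ and $|\hat\mu(\zeta)|\geq|\hat\mu(\xi)|$.*

*Proof.* Stop each sequence at its first prefix $w$, possibly empty, for which $r_w|\xi|<R/r$. These words form a cut set, and each satisfies $r_w|\xi|\geq R$. By (1),
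$$|\hat\mu(\xi)|\leq\sum_wp_w|\hat\mu(r_wO_w^T\xi)|.$$
The weights sum to one, so we may take $\zeta=r_wO_w^T\xi$ for some $w$. ∎

The second lemma is a classical Riesz product estimate, related to inequalities of Zygmund [17] and Chang [2].

**Lemma 3.2.** *Let $f$ be a probability density supported in a bounded set $\Omega\subset\mathbb R^d$, with $f\log f$ integrable. Suppose that $|\xi_0|\geq2$ and $|\xi_{k+1}|\geq3|\xi_k|$ for $0\le k<n$. Then*
$$\sum_{k=0}^n|\hat f(\xi_k)|^2\leq2\int f\log f+C(\Omega).$$

*Proof.* Fix an integrable $\psi\geq0$ with $\psi\geq1$ on $\Omega$ and $\hat\psi(\xi)=0$ for $|\xi|\geq1$. Put $b_k=|\hat f(\xi_k)|$ and $\Sigma=\sum b_k^2$. Choose phases $\varphi_k$ so that
$$G(x)=\sum_kb_k\cos(2\pi\xi_k\cdot x+\varphi_k)$$
satisfies $\int Gf=\Sigma$. For $|y|\leq1$, convexity gives $e^{by}\leq e^{b^2/2}(1+y\tanh b)$. Hence
$$\int_\Omega e^G\leq e^{\Sigma/2}\int\psi(x)\prod_k\big(1+\tanh(b_k)\cos(2\pi\xi_k\cdot x+\varphi_k)\big)dx=e^{\Sigma/2}\int\psi.$$
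The equality holds because every nontrivial sum of the $\xi_k$ with coefficients in $\{0,\pm1\}$ has length at least one. By Jensen's inequality,
$$\Sigma-\int f\log f=\int f\log(e^G/f)\leq\frac\Sigma2+\log\int\psi.\qquad∎$$

*Proof of Theorem 3.1.* Let $B=3/r$ and $s_k=\sup_{|\xi|\geq2B^k}|\hat\mu(\xi)|$. By Lemma 3.1, this supremum is attained at some $\xi_k$ with $2B^k\leq|\xi_k|\leq2B^k/r$. In particular $|\xi_{k+1}|\geq3|\xi_k|$.

By Theorem 2.1, the density $h$ of $\mu$ has $h\log h$ integrable. Lemma 3.2 gives $\sum s_k^2<\infty$, which is the first assertion. Since $s_k$ is nonincreasing, we also have $ks_k^2\to0$, which is the second. ∎

## 4 Absolute Continuity without Power Decay

We now show that the exponent in Theorem 3.1 is optimal. Let $Z_0,Z_1,\dots$ be independent copies of $\sum_{l\geq1}\pm\frac12 3^{-l}$, where the signs are independent and fair. Their law is a translate of the middle third Cantor measure, and has Fourier transform
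$$\Phi(\xi)=\prod_{l\geq1}\cos(\pi\xi/3^l).$$
Put $\rho=\Phi(1)$. The inequality $\cos x\geq1-x^2/2$ gives $0.46<\frac12(1-\frac{\pi^2}{144})\leq\rho<\frac12$.

Fix $M>1$ and a strictly increasing sequence of positive integers with $N_k/M^k\to1$. Set
$$t=\sum_{k\geq1}3^{-N_k}\in(0,\tfrac12),\qquad\alpha=\frac{\log(1/\rho)}{\log M}.$$
Every $\alpha>0$ arises in this way. Let $\mu_A$ be the law of $Z_1+\dots+Z_A+tZ_0$. This is a self similar measure with all ratios equal to $1/3$, and
$$\hat\mu_A(\xi)=\Phi(\xi)^A\,\Phi(t\xi).$$

**Theorem 4.1.**

1. *For every $A\geq1$ there is $c>0$ with $|\hat\mu_A(3^n)|\geq cn^{-\alpha}$ for all $n\geq1$.*
2. *Let $p>1/\alpha$. For all sufficiently large $A$, we have $\hat\mu_A\in L^p(\mathbb R)$ and $\hat\mu_A(\xi)=O((\log|\xi|)^{-\alpha})$.*

*Consequently $\mu_A$ is singular for every $A$ if $\alpha\leq1/2$. For large $A$, it has an $L^2$ density if $\alpha>1/2$, and a continuous density if $\alpha>1$.*

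The consequences follow from Theorem 3.1 and the cases $p=2$ and $p=1$. Example 1 is the case $N_k=2^k$, for which $\alpha>1$ because $\rho<1/2$.

*Proof of part 1.* We have $|\Phi(3^n)|=\rho$ and
$$|\Phi(t3^n)|=\Phi(t)\prod_{j=0}^{n-1}|\cos(\pi t3^j)|,\qquad\Phi(t)>0.$$
Put $N_0=0$ and $\delta_k=\sum_{i>k}3^{N_k-N_i}<1/2$. For $N_{k-1}\leq j<N_k$ we have
$$t3^j\equiv3^{j-N_k}(1+\delta_k)\pmod1,$$
so this block of factors has product at least $\Phi(1+\delta_k)>0$. Since $\Phi$ is Lipschitz and $\sum\delta_k<\infty$, the first $k$ blocks have product at least $c\rho^k$. At most $\log_Mn+C$ blocks are needed, and $\rho^{\log_Mn}=n^{-\alpha}$. ∎

### 4.1 Counting expansions of the frequency

For part 2 we encode frequencies by their nonzero digits, in the spirit of the Erdős–Kahane argument [12]. Write $\xi=m+\theta$, where $m\neq0$ is an integer and $|\theta|\leq1/2$. Expand $m$ in balanced ternary:
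$$m=\sum_{i=1}^Je_i3^{n_i},\qquad e_i=\pm1,\quad n_1>\dots>n_J\geq0.$$
Let $m_i$ be the sum of the first $i$ terms, with $m_0=0$. For an integer $l\geq0$, the sum of $\theta$ and all terms with exponent less than $l$ has modulus at most $3^l/2$. In particular $\|\xi/3^{n_i+1}\|\geq1/6$, and so
$$|\Phi(\xi)|\leq(\sqrt3/2)^J.\tag{4}$$

We locate each exponent relative to a set of landmarks determined by the earlier digits. Put $\mathcal L_1=\{0\}$, and for $i\geq2$ put
$$\mathcal L_i=\{0,n_{i-1}\}\cup\{l\in\mathbb Z:0<l<n_{i-1},\ \|tm_{i-1}/3^l\|\geq1/6\}.$$
Define
$$c_i=\#\{l\in\mathcal L_i:l>n_i\},\qquad d_i=\operatorname{dist}(n_i,\mathcal L_i).$$
Then $d_1=n_1$ and $d_i\leq n_i$. For $i\geq2$ we also have $d_i\leq n_{i-1}-n_i$.

Given $m_{i-1}$, the pair $(c_i,d_i)$ leaves at most two choices for $n_i$, and there are two choices for $e_i$. Hence
$$\text{at most }4^J\text{ integers }m\text{ have a given code }(c_i,d_i)_{i\leq J}.\tag{5}$$
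We show that large values of $c_i$ or $d_i$ force $\Phi(t\xi)$ to be small. We call $\cos(\pi t\xi/3^l)$ the factor at level $l$.

**Lemma 4.1.** $|\Phi(t\xi)|\leq\prod_{i=1}^J0.91^{\,c_i-3}$.

*Proof.* For $i\geq2$, at least $c_i-3$ elements $l$ of $\mathcal L_i$ satisfy $n_i+3\leq l<n_{i-1}$. For these levels $|t(\xi-m_{i-1})|/3^l\leq1/36$, so $\|t\xi/3^l\|\geq5/36$. Each corresponding factor has modulus at most $\cos(5\pi/36)<0.91$. Different values of $i$ use different levels, and $c_1=0$. ∎

To treat the $d_i$, fix an integer $K\geq8$ with $1+4/K\leq M$. Choose $k_0\geq2$ so that for $k\geq k_0$,
$$N_{k+1}\geq(1+3/K)N_k,\qquad N_k-N_{k-1}\geq k,\qquad N_k\geq Kk.$$
Call a pair $(i,k)$ *available* if $k\geq k_0$ and $2KN_k\leq d_i$. An available pair is *blocked* if
$$N_k/K\leq n_i-n_j\leq KN_k$$
for some $j$, and is *free* otherwise. The next lemma is a multiscale count of the kind used by Fröhlich and Spencer [5].

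**Lemma 4.2.** *There are at most $CJ$ blocked pairs, where $C$ does not depend on $\xi$.*

*Proof.* Let $P(x)$ be the largest size of a subset of $\{n_1,\dots,n_J\}$ with mutual distances at least $x$. Fix $k$, and let $u_k$ be the number of $i$ for which $(i,k)$ is blocked.

For these $i$, the intervals $I_i=[n_i-KN_k,n_i]$ are at mutual distance at least $KN_k$, since the gap above $n_i$ is at least $d_i\geq2KN_k$. Each $I_i$ contains two exponents at distance at least $N_k/K$.

Take a set attaining $P(3KN_k)$. Delete its points at distance less than $N_k/K$ from some $I_i$, which removes at most one point for each $i$. Then insert the two exponents from each $I_i$. The resulting set has mutual distances at least $N_k/K$, so
$$u_k\leq P(N_k/K)-P(3KN_k).$$
Choose $\kappa$ with $N_{k+\kappa}\geq3K^2N_k$ for all $k$. Then $u_k\leq P(N_k/K)-P(N_{k+\kappa}/K)$, and summing gives $\sum u_k\leq\kappa J$. ∎

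**Lemma 4.3.** *There is $C_0$, independent of $\xi$, such that $|\Phi(t\xi)|\leq C_0^J\prod_{i=1}^J(1+d_i)^{-\alpha}$.*

*Proof.* Let $(i,k)$ be free, and let $s$ be the least of the exponents $n_j$ with $n_i-n_j<N_k/K$. Then
$$\xi=m_{i-1}+q3^s+R,$$
where $q$ is an integer not divisible by $3$, and
$$|q|\leq\tfrac32\,3^{N_k/K},\qquad|R|\leq\tfrac12\,3^{n_i-KN_k}.$$
The *window* of $(i,k)$ is the set of levels $l=s-N_k+e$ with $1\leq e\leq k$. These levels are positive and satisfy
$$(1-1/K)N_k\leq n_i-l<(1+1/K)N_k.\tag{6}$$

We examine the three terms of $t\xi/3^l$ for $l$ in the window.

The first term is zero if $i=1$. If $i\geq2$, no level $l'$ in $(n_i-d_i,n_i]$ is a landmark, so $\|tm_{i-1}/3^{l'}\|<1/6$ for all of them. Now $\|y\|<1/6$ implies $\|3y\|=3\|y\|$. Applying this from level $l$ down to level $n_i-d_i$ gives
$$\|tm_{i-1}/3^l\|\leq3^{-(d_i-2N_k)}\leq9^{-k}.$$

The second term is $qt3^{N_k-e}$. The digits of $t$ before $N_k$ contribute an integer, and the digit at $N_k$ contributes $q/3^e$. The later digits contribute at most
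$$|q|\cdot\tfrac12\,3^{-3N_k/K}\leq9^{-k}.$$

The third term satisfies $|tR|/3^l\leq3^{(2-K)N_k}\leq9^{-k}$.

Thus $t\xi/3^l$ is within $3\cdot9^{-k}$ of $q/3^e$ modulo one. As $3\nmid q$, we have $\|q/3^e\|\geq3^{-e}$. The product of the factors in the window therefore has modulus at most
$$\prod_{e=1}^k\big(\cos(\pi/3^e)+10\cdot9^{-k}\big)\leq\rho\,(1+Ck9^{-k}).\tag{7}$$

Next we check that the windows of distinct free pairs are disjoint. For pairs with the same $i$, this follows from (6) and $N_{k+1}\geq(1+3/K)N_k$. Let $(i,k)$ and $(i',k')$ be free with $i<i'$. There are two cases.

- If $n_i-n_{i'}>KN_k$, the first window lies above $n_{i'}$ and the second lies below it.
- Otherwise $2KN_{k'}\leq d_{i'}\leq n_i-n_{i'}<N_k/K$. The second window then lies within $2N_k/K$ of $n_i$, so by (6) it misses the first.

Each $i$ belongs to at least $\log_M(1+d_i)-C$ available pairs. By Lemma 4.2, there are at least $\sum_i\log_M(1+d_i)-CJ$ free pairs. Multiply the bounds (7) over these pairs. Since $\sum k9^{-k}<\infty$, the error factors contribute at most $C^J$, and the lemma follows. ∎

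*Proof of part 2 of Theorem 4.1.* Write $p=p_1+p_2$ with $p_1>1/\alpha$ and $p_2>0$. Bound $|\Phi(t\xi)|^{p_1}$ by Lemma 4.3 and $|\Phi(t\xi)|^{p_2}$ by Lemma 4.1. Using (4) and (5),
$$\int_{|\xi|\geq1/2}|\hat\mu_A|^p\leq\sum_{J\geq1}\Bigg[4\,C_0^{p_1}\Big(\frac{\sqrt3}2\Big)^{Ap}\sum_{d\geq0}(1+d)^{-\alpha p_1}\sum_{c\geq0}0.91^{\,p_2(c-3)}\Bigg]^J.$$
The inner sums converge and do not depend on $A$. For large $A$ the bracket is less than one, so $\hat\mu_A\in L^p$.

If also $C_0(\sqrt3/2)^A\leq1$, then (4) and Lemma 4.3 give $|\hat\mu_A(\xi)|\leq(1+n_1)^{-\alpha}$. This is the stated decay, since $n_1=\log_3|\xi|+O(1)$. ∎

## 5 Bernoulli Convolutions and Salem Numbers

The measures of Section 4 show that slow Fourier decay can cause singularity. For Salem numbers it also lowers the dimension.

**Theorem 5.1.** *If $\beta\in(1,2)$ is a Salem number of degree four, then $\dim\nu_\beta<1$.*

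The theorem follows at once from two propositions. The first holds in every degree.

**Proposition 5.1.** *Let $\beta\in(1,2)$ be a Salem number with $\dim\nu_\beta=1$. Then for large $|\xi|$,*
$$|\hat\nu_\beta(\xi)|^2\leq C\,\frac{\log\log|\xi|}{\log|\xi|}.$$

**Proposition 5.2.** *Let $\beta\in(1,2)$ be a Salem number of degree four. Then there are $\zeta_j$ with $|\zeta_j|\to\infty$ and $|\hat\nu_\beta(\zeta_j)|\geq(\log|\zeta_j|)^{-o(1)}$.*

### 5.1 Conditional measures on expansions

*Proof of Proposition 5.1.* Let $Y=X_n+\beta^{-n}U$, where $U$ is uniform on $[0,1)$ and independent of $X_n$. The density of $Y$ is the normalised count of partial expansions
$$f_n(x)=\Big(\frac\beta2\Big)^n\#\Big\{a_1\cdots a_n:\ 0\leq\beta^n\Big(x-\sum_{k=1}^na_k\beta^{-k}\Big)<1\Big\}.$$
The conditional law of $X_n$ given $Y=x$ is
$$\pi_x(y)=\frac{\beta^n\,\mathbb P(X_n=y)}{f_n(x)},\qquad x-\beta^{-n}<y\leq x.$$
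This is a finite level version of Kempton's formula in [8, Section 3.1]. Taking logarithms and expectations gives
$$H_n=n\log\beta-\int f_n\log f_n+\mathbb E\,H(\pi_Y),\tag{8}$$
where $H$ denotes Shannon entropy.

Let $D$ be the degree of $\beta$. If $y$ is in the support of $\pi_x$, then $\beta^ny=\sum a_k\beta^{n-k}$ belongs to $\mathbb Z[\beta]$ and lies in a given interval of length one. Its conjugate under $\beta\mapsto1/\beta$ is bounded, and its other $D-2$ conjugates have modulus at most $n$. The Minkowski embedding of $\mathbb Z[\beta]$ is a lattice, so there are at most $Cn^{D-2}$ such $y$.

Hence $H(\pi_x)\leq(D-2)\log n+C$. By (3) and our assumption, $H_n\geq n\log\beta$. Equation (8) now gives
$$\int f_n\log f_n\leq(D-2)\log n+C.\tag{9}$$

Given a large $|\xi|$, let $n$ be least with $\beta^n\geq2|\xi|$. For $|\zeta|\leq|\xi|$, the Fourier transform of $\beta^{-n}U$ has modulus at least $1/2$, so $|\hat f_n(\zeta)|\geq\frac12|\hat\nu_\beta(\zeta)|$.

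Fix an integer $s$ with $\beta^s\geq3$. At least $cn$ of the frequencies $\xi\beta^{-sk}$, $k\geq0$, have modulus at least $2$. By (2), each has $|\hat\nu_\beta(\xi\beta^{-sk})|\geq|\hat\nu_\beta(\xi)|$. The $f_n$ have a common bounded support, so Lemma 3.2 and (9) yield
$$n\,|\hat\nu_\beta(\xi)|^2\leq C\log n.\qquad∎$$

### 5.2 Large Fourier coefficients in degree four

Let the conjugates of $\beta$ be $\beta,\beta^{-1},\omega,\bar\omega$. For $\xi\in\mathbb Z[\beta]$, write $\xi'$ and $\xi''$ for its images under $\beta\mapsto\beta^{-1}$ and $\beta\mapsto\omega$. Since $\beta$ is a unit, taking traces gives
$$\xi\beta^k+\xi'\beta^{-k}+2\operatorname{Re}(\xi''\omega^k)\in\mathbb Z\qquad(k\in\mathbb Z).\tag{10}$$
Put
$$F(\xi)=|\hat\nu_\beta(\xi)|,\qquad\eta(\xi)=\inf_{k\in\mathbb Z}|\cos(\pi\xi\beta^k)|.$$
We say that a nonzero $\xi\in\mathbb Z[\beta]$ is *$\epsilon$-quiet* if
$$|\xi'|\leq\epsilon,\qquad|\xi''|\leq\epsilon,\qquad|\xi|\leq\beta^T,\quad\text{where }T=\epsilon^{-3/4}.$$
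By (10), such a $\xi$ satisfies $\|\xi\beta^k\|\leq3\epsilon$ for all $k\geq0$.

**Lemma 5.1.** *There is $\eta_0\in(0,1/4]$ such that, for arbitrarily small $\epsilon$, some $\epsilon$-quiet $\xi$ has $\eta(\xi)\geq2\eta_0$.*

*Proof.* By Dirichlet's theorem, there are infinitely many $L$ with $|\omega^L-1|\leq2\pi/L$. Fix $\gamma=\beta^\ell-1$ with $\ell\geq1$ and $|\gamma''|\leq1/20$. For large $L$ of this kind,
$$\xi_L=\beta^L(\beta^L-1)^2\gamma$$
is $2L^{-2}$-quiet. It remains to show that $\liminf\eta(\xi_L)>0$.

If not, then along a subsequence there are integers $j=j(L)$ with
$$\gamma\beta^j-2\gamma\beta^{j+L}+\gamma\beta^{j+2L}\to\tfrac12\pmod1.$$
We may assume that each of the three exponents is constant or tends to $\pm\infty$. If an exponent $e$ tends to $-\infty$, then $\gamma\beta^e\to0$. If it tends to $+\infty$, then by (10),
$$\gamma\beta^e\equiv-2\operatorname{Re}(\gamma''\omega^e)+o(1)\pmod 1.$$

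If no exponent is constant, the sum is within $8|\gamma''|+o(1)\leq0.4+o(1)$ of an integer, a contradiction.

If one exponent is a constant $e_0$, then $\omega^e\to\omega^{e_0}$ for the other two. Modulo one, the limit is then an integer combination of $\gamma\beta^{e_0}$ and $2\operatorname{Re}(\gamma''\omega^{e_0})$. This is an algebraic integer, so it does not lie in $\frac12+\mathbb Z$, again a contradiction. ∎

The next lemma raises $\epsilon$ to a power greater than two, while essentially only squaring the Fourier coefficient.

**Lemma 5.2.** *There is $c_1>0$ such that the following holds for all sufficiently small $\epsilon$. If $\xi$ is $\epsilon$-quiet and $\eta(\xi)\geq\eta_0$, then there are $\tilde\epsilon\leq\epsilon^{11/5}$ and an $\tilde\epsilon$-quiet $\tilde\xi$ with*
$$F(\tilde\xi)\geq c_1F(\xi)^2,\qquad\eta(\tilde\xi)\geq\min\{\eta(\xi),\tfrac12\}-10\epsilon.$$

*Proof.* By Dirichlet's theorem, there is $1\leq q\leq\epsilon^{-2}$ with $|\omega^q-1|\leq2\pi\epsilon^2$. Let $L$ be the least multiple of $q$ with $L\geq2T$, and put
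$$\tilde\xi=\beta^L(\beta^L-1)\xi.$$
Then
$$|\tilde\xi|\leq\beta^{T+2L},\qquad|\tilde\xi'|\leq\epsilon\beta^{-2T},\qquad|\tilde\xi''|\leq\epsilon|\omega^L-1|.$$

If $q\geq2T$, then $L=q$, so $|\tilde\xi''|\leq2\pi\epsilon^3$ and $T+2L\leq3\epsilon^{-2}$. We take $\tilde\epsilon=\epsilon^{14/5}$.

If $q<2T$, then $L<4T$, so $|\tilde\xi''|\leq8\pi T\epsilon^3=8\pi\epsilon^{9/4}$ and $T+2L\leq9T$. We take $\tilde\epsilon=\epsilon^{11/5}$.

In both cases, for small $\epsilon$, the number $\tilde\xi$ is $\tilde\epsilon$-quiet and $L\leq\epsilon^{-2}$.

Put $z_j=\xi\beta^{j+L}-\xi\beta^j=\tilde\xi\beta^{j-L}$. By (2), $F(\tilde\xi)=\prod_{j<L}|\cos\pi z_j|$. We divide the integers $j$ into three ranges.

1. For $j<-L$ we have $|\xi\beta^j|\leq\beta^{-T}\beta^{j+L}$, so
$$|\cos\pi z_j|\geq|\cos(\pi\xi\beta^{j+L})|-\pi\beta^{-T}\beta^{j+L}.$$
As $\eta(\xi)\geq\eta_0$, these factors have product at least $F(\xi)/2$ for small $\epsilon$.

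2. For $-2T\leq j<0$ we have $\|\xi\beta^{j+L}\|\leq3\epsilon$, so
$$|\cos\pi z_j|\geq|\cos(\pi\xi\beta^j)|-3\pi\epsilon.$$
These factors have product at least $F(\xi)(1-6\pi\epsilon T/\eta_0)\geq F(\xi)/2$.

3. For $-L\leq j<-2T$, and for $j\geq0$, we have $\|z_j\|\leq6\epsilon$. At most $2\epsilon^{-2}$ such $j$ are less than $L$. Their factors have product at least $\cos(6\pi\epsilon)^{2\epsilon^{-2}}$, which is bounded below by a positive constant.

Multiplying gives the bound for $F(\tilde\xi)$. The same three estimates give the bound for $\eta(\tilde\xi)$. ∎

*Proof of Proposition 5.2.* Start with an $\epsilon_0$-quiet $\xi_0$ from Lemma 5.1, with $\epsilon_0$ small, and apply Lemma 5.2 repeatedly. This produces $\epsilon_j$-quiet numbers $\xi_j$. The hypothesis $\eta(\xi_j)\geq\eta_0$ persists, since $10\sum\epsilon_j\leq\eta_0$ when $\epsilon_0$ is small. We obtain
$$\epsilon_j\leq\epsilon_0^{(11/5)^j},\qquad c_1F(\xi_j)\geq(c_1F(\xi_0))^{2^j}.$$
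Here $F(\xi_0)>0$, because $\eta(\xi_0)>0$ and the factors in (2) tend to one geometrically. As $11/5>2$, it follows that $F(\xi_j)\geq\epsilon_j^{o(1)}$.

Let $k_j=\lfloor\epsilon_j^{-2}\rfloor$ and $\zeta_j=\xi_j\beta^{k_j}$. By (2),
$$F(\zeta_j)\geq F(\xi_j)\cos(3\pi\epsilon_j)^{k_j}\geq cF(\xi_j).$$
The norm of $\xi_j$ is a nonzero integer and its other conjugates have modulus less than one, so $|\xi_j|\geq1$. Hence $\log|\zeta_j|\geq c\epsilon_j^{-2}$, and the proposition follows. ∎

This completes the proof of Theorem 5.1.

## 6 Further Comments and Questions

We finish with an application to separation conditions. A system of similarities of the line with a common ratio is exponentially separated if, for some $c>0$, distinct words of length $n$ give translations differing by at least $c^n$. Hochman [7] proved that such a measure has dimension one whenever its similarity dimension exceeds one. Nazarov, Peres and Shmerkin [10] found singular convolutions of Cantor measures with dimension sum greater than one, using a Baire category argument. Our results show that singularity is compatible with exponential separation.

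**Proposition 6.1.** *Let $t=\sum_{k\geq1}3^{-5^k}$. The four maps $x\mapsto\frac13(x\pm\frac12\pm\frac t2)$ are exponentially separated, and with equal weights have similarity dimension $\log4/\log3>1$. Their self similar measure is singular.*

*Proof.* The measure is $\mu_1$ with $M=5$. Since $\rho^2>0.46^2>1/5$, we have $\alpha<1/2$, and Theorem 4.1 gives singularity.

Distinct words of length $n$ give translations differing by $3^{-n}(P+tQ)$, where $(P,Q)\in\mathbb Z^2\setminus\{0\}$ and $|Q|<3^n$. If $Q=0$ then $|P|\geq1$. Otherwise, take $k\geq1$ least with $5^k\geq n$, and let $t_k$ be the $k$th partial sum of $t$. Its reduced denominator is $3^{5^k}$, so $\|Qt_k\|\geq3^{-5^k}$. Also $|Q(t-t_k)|\leq\frac123^{-5^k}$. Thus $|P+tQ|\geq\frac123^{-5n}$. ∎

**Question 1:** Does every absolutely continuous *Bernoulli convolution* have power Fourier decay? Our examples use more than two maps. Power decay fails at every Salem number [12], so a positive answer would make all of the corresponding measures singular.

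**Question 2:** Does Theorem 5.1 hold in higher degree? In degree $D$, Dirichlet's theorem improves $\epsilon$ only to $\epsilon^{1+4/(D-2)}$ in Lemma 5.2. The exponent exceeds two only for $D=4$, so our argument stops there.

**Question 3:** Is the integral condition in Theorem 3.1 exactly optimal? That is, given a decreasing function $\varphi$ with $\int_2^\infty\varphi(R)^2\,dR/R<\infty$, is there an absolutely continuous self similar measure with $\limsup|\hat\mu(\xi)|/\varphi(|\xi|)>0$? Theorem 4.1 settles this for powers of the logarithm.
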